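\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\res}[1]{\!\downarrow_{#1}}

\title{\bf A Complete Intersection Theorem\\ for Perfect Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the largest $t$-intersecting families of perfect matchings of $K_{2n}$ for all $n$ and $t$. Each of them consists, for some $r$, of the perfect matchings that contain at least $t+r$ of $t+2r$ fixed disjoint edges. In particular, for $n \geq 3t/2+1$ a $t$-intersecting family has at most $(2(n-t)-1)!!$ members, with equality only for the family of all perfect matchings through $t$ fixed edges. This proves a conjecture of Godsil and Meagher in full. The proof is elementary and uses no computer calculation.
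\end{abstract}

\section{Introduction}

Write $\cM_{2n}$ for the set of perfect matchings of the complete graph $K_{2n}$. A family $\cF \subseteq \cM_{2n}$ is \emph{$t$-intersecting} if $|m \cap m'| \geq t$ for all $m,m' \in \cF$. We ask how large such a family can be, and which families are the largest. There is a natural candidate for each $r\geq 0$ with $t+2r \leq n$. Choose a set $C$ of $t+2r$ disjoint edges, the \emph{core}, and take the \emph{Frankl family}
\[ \{ m \in \cM_{2n} : |m \cap C| \geq t+r \}. \]
For $r=0$ the family is called \emph{canonically $t$-intersecting}, and it has $(2(n-t)-1)!!$ members. Lindzey showed that this choice is the best one when $n$ is large.

\begin{theorem}\label{thm:lindzey}
\emph{\cite{Lindzey18}} Fix $t$ and let $n$ be sufficiently large. Then the largest $t$-intersecting families in $\cM_{2n}$ are the canonically $t$-intersecting ones.
\end{theorem}

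Godsil and Meagher conjectured that $n \geq 3t/2+1$ is enough \cite[Conjecture 16.14.2]{GodsilMeagher}. (This statement was announced in an earlier preprint \cite{Meagher09}, but the later literature treats it as open.) The case $t=1$ has several proofs \cite{GodsilM15,Lindzey17,MeagherM05}. For $t=2$, the bound is due to Fallat, Meagher, and Shirazi \cite{FMS21}, and the characterization of equality to Chase, Dafni, Filmus, and Lindzey \cite{CDFL}. Kupavskii \cite{Kupavskii23} used spread approximations to study $t$-intersecting families of large partitions with prescribed block sizes, a setting that includes perfect matchings. Our main result solves the problem for every $n$ and $t$.

\begin{theorem}[Main Result]\label{thm:main}
For all $1 \leq t \leq n$, every $t$-intersecting family of maximum size in $\cM_{2n}$ is a Frankl family.
\end{theorem}

\begin{corollary}[The Godsil--Meagher Conjecture]\label{cor:gm}
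If $n \geq 3t/2+1$ and $\cF \subseteq \cM_{2n}$ is $t$-intersecting, then
\[ |\cF| \leq (2(n-t)-1)!!, \]
with equality if and only if $\cF$ is canonically $t$-intersecting.
\end{corollary}

\noindent The threshold is sharp: the bound fails whenever $n-t \geq 4$ and $n<3t/2+1$, by (\ref{eq:threshold}) below.

Theorem~\ref{thm:main} is the analogue for perfect matchings of the complete intersection theorem of Ahlswede and Khachatrian \cite{AK97}. The analogue for permutations, that is, perfect matchings of $K_{n,n}$, was conjectured by Ellis, Friedgut, and Pilpel \cite{EllisFP11}. Keller, Kupavskii, Lifshitz, and Sheinfeld \cite{KKLS} recently proved it for all $n$ beyond an absolute constant. Our method is different from theirs, and it needs no lower bound on $n$.

We obtain Theorem~\ref{thm:main} from a stronger statement about pairs. Families $\cA,\cB\subseteq\cM_{2n}$ are \emph{cross $t$-intersecting} if $|m \cap m'| \geq t$ for all $m \in \cA$ and $m' \in \cB$.

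\begin{theorem}\label{thm:cross}
Let $k = n-t \geq 3$ and $n \geq 3k-2$, and let $f$ be the largest size of a $t$-intersecting Frankl family in $\cM_{2n}$. If $\cA,\cB \subseteq \cM_{2n}$ are cross $t$-intersecting and $|\cA|,|\cB| > f/4$, then
\[ (|\cA| - f/4)(|\cB| - f/4) \leq (3f/4)^2. \]
Equality holds if and only if $\cA=\cB$ is a Frankl family of size $f$.
\end{theorem}

Three ingredients of the proof come from earlier work. The map $\phi_e$ below is the matching version of the fixing operation of Cameron and Ku \cite{CameronKu}. Pach and Tardos \cite{PachTardos}, working with vectors, studied cross-intersecting pairs of maximum product by enlarging one family at the expense of the other, and our Lemma~\ref{lem:exchange} follows that idea. Section~\ref{sec:sets} adapts the generating set and pushing--pulling arguments of Ahlswede and Khachatrian \cite{AK97,AK99}; see also \cite{Filmus17}.

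\section{Combinatorial Preliminaries and a Proof Sketch}

Throughout, $k := n-t$ and $[n]:=\{1,\dots,n\}$. For a set $S$ of disjoint edges, let $\cF\res{S} := \{m \in \cF : S \subseteq m\}$, and write $\cF\res{e}$ when $S=\{e\}$. To \emph{pad} one or two families is to add the same new edges, on new vertices, to all their members. Padding raises $n$ and $t$ and leaves $k$ unchanged.

To \emph{switch} two edges $ab,cd$ of a matching is to replace them by $ac,bd$ or by $ad,bc$. For an edge $e=ab$, define $\phi_e : \cM_{2n} \to \cM_{2n}$ as follows. If $e \in m$, then $\phi_e(m) := m$. Otherwise $m$ has edges $ac$ and $bd$, and $\phi_e$ replaces them by $ab$ and $cd$. The fiber of $\phi_e$ over a matching $x \ni e$ consists of $x$ and the matchings obtained from $x$ by switching $e$ with another edge. A member of a given fiber is determined by its edge at $a$, and also by its edge at $b$.

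Let $D_z(i)$ be the number of perfect matchings of $K_{2(z+i)}$ that avoid $i$ given disjoint edges. Adding a new edge to such a matching and switching it with an old edge shows that
\begin{equation}\label{eq:D}
D_z(i+1) \geq 2(z+i)D_z(i).
\end{equation}
Let $\cF_{z,r}(n)$ be the family of perfect matchings of $K_{2n}$ that miss at most $r$ edges of a fixed core of $n-z$ disjoint edges, so that
\[ |\cF_{z,r}(n)| = \sum_{i=0}^r \binom{n-z}{i} D_z(i). \]
The $t$-intersecting Frankl families are those with $z+2r=k$. Let $f(n,k)$ be the largest of their sizes. Note that $f(n,k)\geq(2k-1)!!$.

\begin{lemma}\label{lem:sizes}
Let $k \geq 3$ and $n \geq 3k-2$.
\begin{enumerate}
\item[(i)] We have $f(n,k) \geq k f(n-1,k-1)$, and $f(n,k) \geq (k+1) f(n-1,k-1)$ if $k$ is even. Also $f(n,4) \geq \frac{11}{2} f(n-1,3)$.
\item[(ii)] We have $f(n,k) \geq 4f(n,k-1)$.
\item[(iii)] If $n=3k-2$, then $f(n,k) = (2k-1)!!$, and only $r=0$ attains this value.
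\end{enumerate}
\end{lemma}
\begin{proof}
Let $z+2r = k-1$. Given $x \in \cF_{z,r}(n-1)$, set aside $n-1-z-r$ of its core edges. Add a new edge $e$, and either keep it or switch it with one of the other $z+r$ edges of $x$. This gives $2z+2r+1$ members of $\cF_{z+1,r}(n)$, and $\phi_e$ recovers $x$ from each of them. Hence
\begin{equation}\label{eq:grow}
|\cF_{z+1,r}(n)| \geq (k+z)\,|\cF_{z,r}(n-1)|.
\end{equation}
Since $k+z$ is odd, the first two claims of (i) follow. For $n \geq 10$ we have $f(n-1,3) = 2n-3$ and $f(n,4) \geq |\cF_{2,1}(n)| = 12n-21$, which gives the third.

For $k=3$, part (ii) follows from $f(n,2)=3$. Let $k \geq 4$, so that $k+z \geq 5$. By symmetry, a given core edge is missing from at most an $r/(n-z)$ fraction of $\cF_{z,r}(n)$, and $n-z > 6r$. Thus $|\cF_{z,r}(n-1)| \geq \frac56 |\cF_{z,r}(n)|$, and (\ref{eq:grow}) gives $f(n,k) \geq \frac{25}{6} f(n,k-1)$.

For (iii), let $z+2r=k$ with $z\geq 2$. Taking nested cores, we find
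\[ |\cF_{z,r}(n)| - |\cF_{z-2,r+1}(n)| = \binom{t+2r}{r}\left( D_{z-2}(r+2) - \frac{t+r}{r+1}\,D_{z-2}(r+1) \right). \]
For $r=0$ this is
\begin{equation}\label{eq:threshold}
\big((2k-3)^2+1 - t(2k-4)\big)(2k-5)!!,
\end{equation}
which is positive for $t = 2k-2$, and negative for $t \geq 2k-1$ when $k \geq 4$. For $r \geq 1$ and $t=2k-2$ the difference is nonnegative by (\ref{eq:D}), because $(t+r)/(r+1) < k \leq 2(z+r-1)$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $m_1,m_2 \in \cM_{2n}$ be distinct. At most three perfect matchings share $n-2$ or more edges with both. If $|m_1 \cap m_2| = n-2$, they are the three that contain $m_1 \cap m_2$.
\end{lemma}
\begin{proof}
Such a matching is $m_1$ or arises from $m_1$ by one switch. Let $d := |m_1 \setminus m_2|\geq 2$. A switch that uses an edge of $m_1 \cap m_2$ destroys that edge and creates no edge of $m_2$, which settles the case $d=2$. If $d \geq 3$, the switch must create at least $d-2$ of the $d$ edges of $m_2 \setminus m_1$. Different switches create different edges, so there are at most $d/(d-2) \leq 3$ of them.
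\end{proof}

We can now reduce the main result to Theorem~\ref{thm:cross}.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:gm}]
If $k \leq 1$, a $t$-intersecting family has at most one member. If $k=2$, Lemma~\ref{lem:two} shows that the largest families are canonical. Let $k \geq 3$. If $n \geq 3k-2$, apply Theorem~\ref{thm:cross} with $\cA=\cB=\cF$.

The hypothesis of Corollary~\ref{cor:gm} is equivalent to $n \leq 3k-2$. In this case pad $\cF$ until $n = 3k-2$. By the previous case and Lemma~\ref{lem:sizes}(iii), $|\cF| \leq (2k-1)!!$, with equality only if the padded family is canonical. The new edges then belong to its core, so $\cF$ is canonical.
\end{proof}

\subsection*{Proof Sketch}
One would like to compress a family towards a fixed perfect matching using the maps $\phi_e$. This can shrink the family, because two members may be forced onto the same image. With a pair of families there is another move. We may delete from $\cB$ the members that obstruct compression at $e$, and then enlarge $\cA$. Four vertices carry three perfect matchings, so $\cA$ gains at least $3/2$ times as many members as it had obstructions. In a pair that maximizes the product in Theorem~\ref{thm:cross}, the obstructions at $e$ are therefore either absent or numerous.

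If they are numerous and $e$ lies in many members of $\cA$, then $\phi_e$ produces a large pair with a smaller value of $k$, contradicting induction. This leads to our key lemma: there is a single perfect matching that carries $t$ common edges of every $m\in\cA$ and $m'\in\cB$. What remains is a weighted problem about subsets of $[n]$, where similar exchanges force both families to be of the form $\cF_{z,r}(n)$. Subtracting $f/4$ from each size rules out pairs in which the two values of $r$ differ.

\section{Optimal Pairs and Exchanges}\label{sec:exchange}

We prove Theorem~\ref{thm:cross} by induction on $k$. Fix $k \geq 3$ and $n \geq 3k-2$, so that $t \geq 2k-2$, and put $f := f(n,k)$. If $k \geq 4$, assume that the theorem holds for $k-1$.

Call a cross $t$-intersecting pair $(\cA,\cB)$ \emph{optimal} if the numbers
\[ A := |\cA| - f/4 \qquad\text{and}\qquad B := |\cB| - f/4 \]
are positive and $AB$ is as large as possible. It suffices to show that in every optimal pair $\cA=\cB$ is a Frankl family. We always name the families so that $A \leq B$. Comparison with a Frankl family gives
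\begin{equation}\label{eq:basic}
AB \geq (3f/4)^2, \qquad B \geq 3f/4, \qquad f \leq |\cB| \leq 4B/3.
\end{equation}
An optimal pair is \emph{maximal}: every matching that $t$-intersects all members of one family belongs to the other.

Given $\cQ \subseteq \cB$, we say that deleting $\cQ$ \emph{frees} a matching $m \notin \cA$ if $m$ $t$-intersects every member of $\cB \setminus \cQ$. We use the same term with $\cA$ and $\cB$ interchanged.

\begin{lemma}[Exchange Lemma]\label{lem:exchange}
Let $(\cA,\cB)$ be optimal, let $\cP \subseteq \cA$ and $\cQ \subseteq \cB$, and put $\alpha := |\cP|/A$ and $\beta := |\cQ|/B$.
\begin{enumerate}
\item[(i)] If deleting $\cQ$ frees at least $\gamma A$ matchings, where $\gamma\geq0$, then $\beta \geq \gamma/(1+\gamma)$. If deleting $\cP$ frees at least $\gamma B$ matchings, then $\alpha \geq \gamma/(1+\gamma)$.
\item[(ii)] Suppose that deleting $\cQ$ frees at least $\lambda|\cP|$ matchings and deleting $\cP$ frees at least $\mu|\cQ|$ matchings, where $\lambda,\mu>0$. If one of $\cP,\cQ$ is nonempty, then both are, and
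\[ \beta \geq \frac{\lambda - 1/\mu}{\lambda+1}. \]
If moreover $\lambda=\mu$, then $\alpha,\beta \geq 1-1/\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), we may assume $\beta<1$. Delete $\cQ$ from $\cB$ and add the freed matchings to $\cA$. Optimality gives $(1+\gamma)(1-\beta) \leq 1$. The second statement is symmetric.

In (ii), part (i) gives $\beta \geq \lambda\alpha/(1+\lambda\alpha)$ and $\alpha \geq \mu\beta/(1+\mu\beta)$. So both numbers are positive, and
\[ \frac1\beta \leq 1 + \frac{1}{\lambda\alpha} \leq 1 + \frac1\lambda + \frac{1}{\lambda\mu\beta}. \]
Rearranging gives the bound on $\beta$, and the bound on $\alpha$ is symmetric.
\end{proof}

Fix an optimal pair and an edge $e$. We say that $m \in \cA$ and $m' \in \cB$ \emph{clash at $e$} if neither contains $e$ and fewer than $t$ of their common edges are disjoint from $e$. The edge $e$ is \emph{bad} if some clash occurs at $e$, and \emph{good} otherwise. Let $\cA_e^\circ$ and $\cB_e^\circ$ be the sets of members that take part in a clash at $e$, and put
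\[ \cA'_e := \phi_e(\cA_e^\circ), \qquad \cB'_e := \phi_e(\cB_e^\circ). \]

\begin{lemma}\label{lem:bad}
If $e$ is good, then $\phi_e(\cA) \subseteq \cA$. If $e$ is bad, then
\[ |\cB_e^\circ| \geq B/3 \qquad\text{and}\qquad |\cB'_e| \geq B/6, \]
and every member of $\cA\res{e}$ shares at least $t$ edges other than $e$ with every member of $\cB'_e$. The same holds with the roles of the two families interchanged.
\end{lemma}
\begin{proof}
Let $e=ab$. For a matching $m$ that avoids $e$, let $y(m)$ be the set of its $n-2$ edges disjoint from $e$. Exactly three perfect matchings contain $y(m)$. They lie in one fiber of $\phi_e$, and one of them is $\phi_e(m)$. If $m \in \cA$ and $m' \in \cB \setminus \cB_e^\circ$, then
\begin{equation}\label{eq:y}
|y(m) \cap m'| \geq t.
\end{equation}
This is clear if $e \in m'$, and otherwise it says that $m$ and $m'$ do not clash. The claim about good edges follows by maximality.

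Now suppose that $m = y(m) \cup \{ac,bd\}\in\cA$ clashes with $m'\in\cB$. Then $m'$ contains $ac$ or $bd$, so it contains none of $ab,cd,ad,bc$. Therefore neither $x := \phi_e(m)$ nor $y(m) \cup \{ad,bc\}$ shares $t$ edges with $m'$, and neither is in $\cA$. A member of $\cA$ in the fiber over $x$ must gain on $x$, so it contains the edge of $m'$ at $a$ or the edge of $m'$ at $b$. Hence this fiber contains at most two members of $\cA$.

Delete $\cB_e^\circ$. If $m$ is the only member of $\cA$ in its fiber, then (\ref{eq:y}) shows that two matchings in the fiber are freed. If there is a second member $m_2$, then $e\notin m_2$ and $y(m_2) \neq y(m)$. In this case five matchings in the fiber contain $y(m)$ or $y(m_2)$, and three of them are freed. In total we free at least $\frac32|\cA_e^\circ|$ matchings.

The same argument applies to the other family, so Lemma~\ref{lem:exchange}(ii) gives $|\cA_e^\circ| \geq A/3$ and $|\cB_e^\circ| \geq B/3$. Since $\phi_e$ is at most two-to-one on these sets, the bounds on $|\cA'_e|$ and $|\cB'_e|$ follow. Finally, if $m \in \cA\res{e}$ and $m' \in \cB_e^\circ$, then $m \cap m' \subseteq y(m') \subseteq \phi_e(m') \setminus \{e\}$.
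\end{proof}

The heart of the proof is the following statement.

\begin{lemma}[Key Lemma]\label{lem:key}
For every optimal pair $(\cA,\cB)$ there is a perfect matching $H$ such that $|m \cap m' \cap H| \geq t$ for all $m \in \cA$ and $m' \in \cB$.
\end{lemma}

\noindent We first show that it implies Theorem~\ref{thm:cross}, and then prove it in Section~\ref{sec:key}.

\section{From the Key Lemma to Frankl Families}\label{sec:sets}

Let $H = \{e_1,\dots,e_n\}$ be as in the key lemma. The \emph{support} of a matching $m$ is $\{i : e_i \notin m\}$. A set $X \subseteq [n]$ is the support of exactly $D_0(|X|)$ matchings, and we call this number its \emph{weight}. Singletons have weight zero and all other sets have positive weight. The total weight of a set system $\fA$ is denoted by $\|\fA\|$.

Call $X,Y\subseteq[n]$ \emph{compatible} if $|X \cup Y| \leq k$. Two systems $\fA,\fB$ are compatible if every $X \in \fA$ is compatible with every $Y \in \fB$. The matchings with supports in $\fA$ and in $\fB$ then form a cross $t$-intersecting pair, and we call $(\fA,\fB)$ optimal if that pair is optimal. By the key lemma and maximality, our pair $(\cA,\cB)$ arises in this way from its own systems of supports. Lemma~\ref{lem:exchange} applies to optimal pairs of systems, with weights in place of cardinalities.

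For $i<j$, the \emph{$(i,j)$-shift} replaces $j$ by $i$ in every set that contains $j$ but not $i$, unless the resulting set is already in the system. A system is \emph{shifted} if no shift changes it. Shifting preserves weights, and applying the same shift to two compatible systems keeps them compatible (see \cite{Frankl87}). So finitely many shifts lead to a shifted optimal pair.

Now replace $\fA$ by the system of all sets compatible with every member of $\fB$, and then enlarge $\fB$ in the same way. By optimality, only singletons are added. The systems remain shifted: if $X-j+i$ is incompatible with $Y$ while $X$ is compatible with $Y$, then $j\in Y$, $i\notin Y$, and $X$ is incompatible with $Y-j+i$. The new pair is maximal, and in particular both systems are closed under taking subsets.

\begin{lemma}\label{lem:shifted}
If $(\fA,\fB)$ is optimal, shifted, and maximal, then for some $z,r$ with $z+2r=k$,
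\[ \fA = \fB = \{X \subseteq [n] : |X \setminus [z]| \leq r\}. \]
\end{lemma}
\begin{proof}
Call $(X,Y) \in \fA \times \fB$ \emph{tight} if $|X \cup Y| = k$. Tight pairs exist by maximality. Let $z$ be the largest integer such that $[z] \subseteq X \cup Y$ for all tight pairs. By maximality, both systems are closed under adding elements of $[z]$.

\medskip\noindent\emph{Step 1: the element $i := z+1$.} Some tight pair has $i \notin X \cup Y$. Every such pair has $X \cap Y \subseteq [z]$, since otherwise we could replace a common element by $i$ in $X$ and enlarge the union. So $r := |X \setminus [z]|$ and $s := |Y \setminus [z]|$ satisfy $r+s = k-z$. Fix values $r,s$ that occur.

Suppose that $r=0$. Then $Y \cup [z] \in \fB$ has $k$ elements and avoids $i$, so $\{i\} \notin \fA$. As $\fA$ is shifted, it consists of subsets of $[z]$. Now $(2z-1)!! \geq \|\fA\| > f/4$ forces $z=k$, and by maximality both systems consist of all subsets of $[k]$. The case $s=0$ is symmetric. We may therefore assume that $r,s \geq 1$.

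Let $\fP \subseteq \fA$ and $\fQ \subseteq \fB$ consist of the sets that occur in tight pairs avoiding $i$ with these values of $r$ and $s$. For $X \in \fP$, the set $X+i$ is not in $\fA$, but it is compatible with every member of $\fB \setminus \fQ$. As $X \neq \emptyset$, its weight is at least four times that of $X$, by (\ref{eq:D}). The same holds with the two systems interchanged. One set of a tight pair has at least two elements, so $\|\fP\|+\|\fQ\|>0$. Lemma~\ref{lem:exchange}(ii) gives $\|\fQ\| \geq 3B/4$.

No set of $\fQ$ contains $i$, and $\|\fB\| \leq 4B/3$. Since $\fB$ is shifted, we conclude that
\begin{equation}\label{eq:712}
\|\{Y \in \fB : j \in Y\}\| \leq 7B/12 \qquad \text{for all } j > z.
\end{equation}

\noindent\emph{Step 2: symmetry.} Let $j\geq 0$ be least such that both systems are invariant under all permutations of $L := \{j+1,\dots,n\}$. We claim that $j \leq z$, so suppose that $j>z$. One of the systems has a set containing $j$ that leaves the system when $j$ is replaced by some new element of $L$. By maximality, there is a tight pair with $j \in X \cap Y$.

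Every such pair has $[j] \subseteq X \cup Y$, since otherwise we could replace $j$ in $X$ by a smaller element outside $X\cup Y$. So exactly $t$ elements of $L$ lie outside $X \cup Y$. The symmetry of $L$ then gives $X \cap Y \cap L = \emptyset$. Thus $a := |X \cap L|$ and $b := |Y \cap L|$ satisfy $a+b = k-j$ and $|L| = t+a+b$.

Fix values $a,b$ that occur, and now let $\fP$ and $\fQ$ consist of the sets in such tight pairs. Both are invariant under permutations of $L$. Consider the sets $X-j+l$ with $X \in \fP$ and $l \in L \setminus X$. None is in $\fA$, and each is compatible with every member of $\fB \setminus \fQ$. Their total weight is $\|\fP\|\binom{|L|}{a+1}/\binom{|L|}{a}$. Hence Lemma~\ref{lem:exchange}(ii) applies with
\[ \lambda = \frac{t+b}{a+1} \qquad\text{and}\qquad \mu = \frac{t+a}{b+1}. \]

In particular, both $\fP$ and $\fQ$ have positive weight. If $j=1$, their sets have sizes $a+1$ and $b+1$, so $a,b \geq 1$. In all cases, then, $a,b \leq k-2$ and $a+b \leq k-1$. From $t \geq 2k-2$ we get
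\[ t \geq \max\{4,\ 2a+2,\ 2b+2,\ 2a+2b\}, \]
and so $\lambda,\mu \geq 2$. There are three cases.
\begin{itemize}
\item If $a=b$, then $\lambda=\mu \geq 5/2$.
\item If $a>b=0$, then $\mu \geq 5$. If $a>b\geq 1$, then $\lambda>2$ and $\mu \geq (5b+3)/(b+1) \geq 4$.
\item If $a<b$, then $\lambda \geq 4$ by the same computation.
\end{itemize}
In each case $(\lambda-1/\mu)/(\lambda+1) > 7/12$. So $\|\fQ\| > 7B/12$, which contradicts (\ref{eq:712}).

\medskip\noindent\emph{Step 3: conclusion.} Membership in either system now depends only on the number of elements outside $[z]$. So the two families of matchings are $\cF_{z,r}(n)$ and $\cF_{z,s}(n)$ for some $r,s$ with $z+r+s \leq k$. If $z+2\min\{r,s\} < k$, then one of them has size at most $f(n,k-1) \leq f/4$ by Lemma~\ref{lem:sizes}(ii). This is impossible, so $r=s$ and $z+2r=k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
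For $Z \subseteq [n]$ with $|Z|+2r=k$, let $\fF(Z,r)$ be the system of sets $X$ with $|X| \neq 1$ and $|X \setminus Z| \leq r$. This is the system of supports of a Frankl family. By Lemma~\ref{lem:shifted}, a sequence of shifts takes the supports of $\cA$ and of $\cB$ to one and the same $\fF(Z,r)$. It remains to undo the shifts one at a time.

Suppose that the $(i,j)$-shift takes both of the compatible systems $\fA,\fB$ to $\fF(Z,r)$. If $\fF(Z,r)$ is invariant under the transposition of $i$ and $j$, then no set was moved. Otherwise $i \in Z$ and $j \notin Z$. Let $\mathfrak{U}$ consist of the nonempty sets $U \subseteq [n] \setminus \{i,j\}$ with $|U \setminus Z| = r$. For each $U \in \mathfrak{U}$, each system contains exactly one of $U+i$ and $U+j$. On all other sets, both systems agree with $\fF(Z,r)$.

Join $U,U' \in \mathfrak{U}$ when $|U \cup U'| = k-1$. By compatibility, the choice that $\fA$ makes for $U$ equals the choice that $\fB$ makes for any neighbor $U'$. The sets containing $Z-i$ induce the Kneser graph on the $r$-subsets of a set of size $t+2r-1 \geq 2r+1$. This graph is connected and not bipartite; for $r=0$ it is a single loop. Every other $U$ has a neighbor in it. Hence all the choices agree, and $\fA=\fB$ is either $\fF(Z,r)$ or $\fF(Z-i+j,r)$.

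So every optimal pair consists of two copies of a Frankl family, which must have size $f$.
\end{proof}

\section{Proof of the Key Lemma}\label{sec:key}

Let $(\cA,\cB)$ be optimal. Choose a maximal set $H$ of disjoint good edges, and let $h := |H|$. Let $W$ be the set of vertices not covered by $H$, and let $w := n-h = |W|/2$. An edge is \emph{inner} if both its ends lie in $W$. By the choice of $H$, every inner edge is bad. An edge is \emph{relevant} if it is inner or belongs to $H$. Write $\kappa(m,m')$ for the number of relevant edges in $m \cap m'$.

\begin{lemma}\label{lem:relevant}
We have $\kappa(m,m') \geq t$ for all $m \in \cA$ and $m' \in \cB$.
\end{lemma}
\begin{proof}
Suppose that $m$ and $m'$ share an irrelevant edge $g$. Then $g$ meets some $e \in H$, and neither matching contains $e$. We have $\phi_e(m) \in \cA$ by Lemma~\ref{lem:bad}. Both new edges of $\phi_e(m)$ meet $g$, so $\phi_e(m) \cap m' \subseteq (m \cap m') \setminus \{g\}$. Repeating this step, we reach a member of $\cA$ whose common edges with $m'$ are all relevant and all lie in $m$.
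\end{proof}

It therefore suffices to show that $W$ is empty. For the rest of this section, assume that it is not. Then $w \geq 2$, because if $w=1$, Lemma~\ref{lem:relevant} would show that the only inner edge is good.

Call a matching $m$ \emph{loose} if $H \not\subseteq m$. A loose matching has at least two irrelevant edges, namely those at the two ends of a missing edge of $H$. The \emph{deficiency} of $m$ is $t - |m \cap H|$, and $m$ is \emph{deficient} if this number is positive. We shall use the following consequence of Lemma~\ref{lem:relevant} repeatedly.

\begin{quote}
$(*)$\quad A member of one family with deficiency $j \geq 1$ has at most $k+j$ inner edges, and at most $k+j-2$ if it is loose. Every member of the other family contains at least $j$ of them.
\end{quote}

\subsection*{Finding a Deficient Member}

\begin{lemma}\label{lem:deficient}
The family $\cB$ has a deficient member.
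\end{lemma}
\begin{proof}
Suppose not, so that $h \geq t$. If $\cA$ has a deficient member, let $\cN := \cB\res{H}$. Otherwise let $\cN := \emptyset$. We claim that
\begin{equation}\label{eq:N}
|\cN| \leq 8B/45.
\end{equation}
Indeed, suppose that $\cA$ has a deficient member. It has at most $w$ inner edges, so $(*)$ gives $|\cN| \leq w(2w-3)!!$. If $h=t$, then $w=k$ and $\cB = \cN$, so $|\cB| < (2k-1)!!\leq f$, contrary to (\ref{eq:basic}). Thus $w \leq k-1$, and
\[ \frac{|\cN|}{B} \leq \frac{4(k-1)}{3(2k-1)(2k-3)} \leq \frac{8}{45}. \]

Say that an inner edge $g$ is \emph{pivotal} in a member $m$ of one family if some member $m'$ of the other family has $g \in m \cap m'$ and $\kappa(m,m')=t$. Let $\cA_g$ and $\cB_g$ be the sets of members in which $g$ is pivotal. A member of $\cA$ or of $\cB \setminus \cN$ that is not loose shares $t$ edges of $H$ with every member of the other family. So it has no pivotal edge, and it takes part in no clash at an inner edge.

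Let $m \in \cA_g$, which is necessarily loose, and switch $g$ with an irrelevant edge of $m$. This can be done in at least four ways. Each resulting matching $t$-intersects all of $\cB \setminus \cB_g$. It is not in $\cA$, because it shares only $t-1$ relevant edges with a member that witnesses that $g$ is pivotal in $m$. Since $\phi_g$ recovers $m$, deleting $\cB_g$ frees at least $4|\cA_g|$ matchings. In the same way, deleting $\cA_g$ frees at least four matchings for each loose member of $\cB_g$.

Let $\cB_g$ have $\ell_g B$ loose members and $\nu_g B$ other members. The latter lie in $\cN$. Applying Lemma~\ref{lem:exchange}(i) twice gives
\[ \ell_g + \nu_g \geq \frac{16\ell_g}{1+20\ell_g}. \]
The concave function $16\ell/(1+20\ell) - \ell$ exceeds $8/45$ at $\ell = 1/60$ and at $\ell=1/2$. By (\ref{eq:N}), either $\ell_g > 1/2$ or $\ell_g < 1/60$. In the first case $|\cB_g| \geq 8B/11$, and we call $g$ \emph{big}. In the second case $\nu_g \geq 11\ell_g$.

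Two big edges cannot share a vertex, as $|\cB| \leq 4B/3$. Let $e=ab$ be a big edge if there is one, and any inner edge otherwise. Then no other inner edge meeting $e$ is big. Let $\mathcal{L}$ be the set of loose members of $\cB$ in which some edge other than $e$ that meets $e$ is pivotal. A member of $\cN$ has at most two edges meeting $e$, so $|\mathcal{L}| \leq 2|\cN|/11$.

Let $\mathcal{J} := \cB_e^\circ \setminus (\cN \cup \mathcal{L})$. All its members are loose. We claim that $|\mathcal{J}| \leq |\mathcal{L}|$. Take $m \in \mathcal{J}$ with edges $ac$ and $bd$, and let $m' \in \cA$ clash with $m$ at $e$. Neither $ac$ nor $bd$ is pivotal in $m$. Hence both are inner edges of $m'$, and $\kappa(m,m') = t+1$. Choose an irrelevant edge $uv$ of $m$ with $u \notin W$, and let $m^+$ be obtained from $m$ by replacing $ac,uv$ with $au,cv$. Then $m^+$ is loose, and $m^+ \in \cB$ by maximality, because $ac$ is not pivotal in $m$. Also $\kappa(m^+,m') = t$, so $bd$ is pivotal in $m^+$. Thus $m^+ \in \mathcal{L}$.

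Suppose that $m_2^+ = m^+$ for another $m_2 \in \mathcal{J}$, and let $ac_2$ be the edge of $m_2$ at $a$. We have $c_2 \neq c$, since $m = \phi_{ac}(m^+)$ and $m_2 = \phi_{ac_2}(m^+)$. The set $m_2 \setminus m^+$ consists of $ac_2 \notin m'$ and an irrelevant edge, so $\kappa(m_2,m') \leq t$. As $bd \in m_2\cap m'$, the edge $bd$ is pivotal in $m_2$, a contradiction. This proves the claim.

Altogether,
\[ |\cB_e^\circ| \leq |\cN| + 2|\mathcal{L}| \leq \frac{15}{11}\cdot\frac{8B}{45} = \frac{8B}{33} < \frac B3. \]
Since $e$ is bad, this contradicts Lemma~\ref{lem:bad}.
\end{proof}

\subsection*{Reducing to a Smaller Value of $k$}

For every inner edge $e$, Lemma~\ref{lem:bad} and (\ref{eq:basic}) give
\begin{equation}\label{eq:eighth}
|\cB'_e| \geq B/6 \geq f/8 \geq (2k-1)!!/8.
\end{equation}
We say that we are in the \emph{pure case} if neither family has a loose member, and either $h=t-1$, or $k=5$ and $h=t-2$.

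\begin{lemma}\label{lem:pure}
Suppose that $\cB$ has no loose member, and that either $h=t-1$, or $k=5$ and $h=t-2$. Then we are in the pure case.
\end{lemma}
\begin{proof}
Let $s := t-h$, so that $w = k+s$. Suppose that $\cA$ has a loose member. Its deficiency $j$ is at least $s+1$. Discard $j-s-1$ of its inner edges. By $(*)$, this leaves a set $E$ of at most $k+s-1$ disjoint inner edges such that every member of $\cB$ contains at least $s+1$ of them. Choose $e \in E$. Every member of $\cB'_e$ contains $H$, $e$, and at least $s+1$ edges of $E \setminus \{e\}$. If $s=1$, then
\[ |\cB'_e| \leq \binom{k-1}{2}(2k-5)!! < (2k-1)!!/8. \]
If $s=2$ and $k=5$, then $|\cB'_e| \leq |\cF_{1,2}(6)| = 111 < 945/8$. Both bounds contradict (\ref{eq:eighth}).
\end{proof}

Let $p$ be the maximum of $|\cA\res{e}|/|\cA|$ over all inner edges $e$. By $(*)$, a member of $\cB$ with deficiency $j \geq 1$ gives $p \geq j/(k+j)$, and it gives $p \geq j/(k+j-2)$ if it is loose. In particular, Lemma~\ref{lem:deficient} gives $p \geq 1/(k+1)$. Outside the pure case we have
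\begin{equation}\label{eq:p}
p \geq \min\left\{ \frac{1}{k-1},\ \frac{2}{k+2} \right\}.
\end{equation}
Indeed, if (\ref{eq:p}) fails, then every deficient member of $\cB$ contains $H$ and has deficiency one. So $h=t-1$. All members of $\cB$ are then deficient, hence not loose, and Lemma~\ref{lem:pure} applies.

\begin{lemma}\label{lem:reduce}
Let $k \geq 4$ and $q>2$. Suppose that $q \leq f/f(n-1,k-1)$, or that we are in the pure case and $q \leq 2k-1$. Measure all sizes, including $A$ and $B$, in units of $f/(4q)$. Then
\begin{equation}\label{eq:units}
|\cA| = A+q, \qquad AB \geq 9q^2, \qquad B \geq 3q,
\end{equation}
and every inner edge $e$ satisfies
\begin{equation}\label{eq:reduce}
\big(|\cA\res{e}| - 1\big)\big(B/6 - 1\big) \leq 9.
\end{equation}
Consequently, if $pq \geq 1$, then $(4pq-1)(q-2) \leq 18$.
\end{lemma}
\begin{proof}
The relations (\ref{eq:units}) restate the definition of $A$ and (\ref{eq:basic}). By Lemma~\ref{lem:bad}, removing $e$ from the members of $\cA\res{e}$ and $\cB'_e$ leaves a cross $t$-intersecting pair in $\cM_{2(n-1)}$. The induction hypothesis applies to this pair, with $f' := f(n-1,k-1)$ in place of $f$.

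In the pure case we may remove $H$ as well. This leaves matchings with $k-1+t-h \leq 3k-5$ edges, which we pad until they have exactly $3(k-1)-2$. By Lemma~\ref{lem:sizes}(iii), the induction hypothesis then applies with $f' := (2k-3)!!\leq f/(2k-1)$.

Under either assumption on $q$, we have $f' \leq 4$ in the chosen units. Since $|\cB'_e| \geq B/6>1$, inequality (\ref{eq:reduce}) follows.

Now let $pq \geq 1$, and take $e$ with $|\cA\res{e}| = p|\cA|$. The left side of (\ref{eq:reduce}) is at least
\[ \left( \frac{9pq^2}{B} + pq - 1 \right)\left( \frac B6 - 1 \right). \]
This expression is increasing in $B$, and at $B=3q$ it equals $(4pq-1)(q-2)/2$.
\end{proof}

We complete the proof by reaching a contradiction for every $k$.

\begin{proof}[Proof of Lemma~\ref{lem:key}]
\emph{Case 1: $k=3$.} Here $f \geq 15$. Let $e$ be an inner edge. After $e$ is removed, each member of $\cA\res{e}$ differs from each member of $\cB'_e$ in at most two edges. Since $|\cB'_e| \geq 2$ by (\ref{eq:eighth}), Lemma~\ref{lem:two} gives $|\cA\res{e}| \leq 3$. Moreover, if $|\cA\res{e}| \geq 2$, then $|\cB'_e| \leq 3$, so $B \leq 18$ and $A \geq (45/4)^2/18 > 7$. Thus
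\[ p|\cA| \leq 3, \qquad\text{and}\qquad p|\cA| > 1 \ \text{ implies } \ A>7. \]
Outside the pure case, $p \geq 2/5$ and $|\cA| \geq 4$. Hence $A>7$, so $|\cA| \geq 11$ and $p|\cA| > 3$, a contradiction.

In the pure case $w=4$, so $B < 105$. This gives $A>1$ and $|\cA| \geq 5$. As $p \geq 1/4$, we again get $A>7$. Then $|\cA'_e| \geq A/6 > 1$ for every inner edge $e$, and Lemmas~\ref{lem:bad} and~\ref{lem:two} give $|\cB\res{e}| \leq 3$. Every member of $\cB$ contains one of the four inner edges of a fixed member of $\cA$. So $|\cB| \leq 12 < f$, a contradiction.

\medskip\noindent\emph{Case 2: the pure case with $k \geq 4$.} Take $q = 2k-1 \geq 7$. Then $pq \geq (2k-1)/(k+1) \geq 7/5$, and so $(4pq-1)(q-2) \geq 23$. This contradicts Lemma~\ref{lem:reduce}.

\medskip\noindent\emph{Case 3: $k=4$ or $k \geq 6$, outside the pure case.} By (\ref{eq:p}), $p \geq 1/(k-1)$. Lemma~\ref{lem:sizes}(i) allows us to take $q = 11/2$ for $k=4$, $q=7$ for $k=6$, and $q=k$ for $k \geq 7$. In each case $pq>1$, and $(4pq-1)(q-2)$ is at least
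\[ \frac{133}{6}, \qquad 23, \qquad \frac{(3k+1)(k-2)}{k-1} \geq \frac{55}{3}, \]
respectively. All three values exceed $18$, contradicting Lemma~\ref{lem:reduce}.

\medskip\noindent\emph{Case 4: $k=5$, outside the pure case.} Now $p \geq 1/4$, and Lemma~\ref{lem:reduce} with $q=5$ gives $p \leq 7/20$. So $\cB$ has no member of deficiency three or more, and no loose member of deficiency two. If $h<t$, it follows that $h \geq t-2$ and that $\cB$ has no loose member, and Lemma~\ref{lem:pure} puts us in the pure case. Hence $h \geq t$. A deficient member $m_0 \in \cB$ is therefore loose and has deficiency one. Let $S := m_0 \cap H$, and let $E$ be the set of inner edges of $m_0$. Then $|S| = t-1$ and $|E| \leq 4$.

We claim that $|\cA\res{S \cup \{e\}}| \leq 105$ for each $e \in E$. Exactly ten vertices are not covered by $S \cup \{e\}$. Suppose first that some $x \in \cB'_e$ does not contain $S$. By Lemma~\ref{lem:bad}, every member of $\cA\res{S \cup \{e\}}$ shares at least two edges with $x$ on these ten vertices. So there are at most $|\cF_{0,3}(5)| = 101$ such members. Otherwise, removing $S \cup \{e\}$ from the members of $\cA\res{S \cup \{e\}}$ and $\cB'_e$ leaves a cross $1$-intersecting pair in $\cM_{10}$. Pad it to $\cM_{20}$. By the induction hypothesis, one of the two families has at most $f(10,4)=105$ members. Since $|\cB'_e| \geq 945/8 > 105$, the claim follows.

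Every member of $\cA$ contains an edge of $E$, so $|\cA\res{S}| \leq 420$. Every member of $\cA \setminus \cA\res{S}$ contains at least two edges of $E$, by Lemma~\ref{lem:relevant}. Hence some $e \in E$ satisfies
\[ |\cA\res{e}| \geq \max\{\, |\cA|/4,\ |\cA|/2 - 105 \,\}. \]
Pass to the units of Lemma~\ref{lem:reduce} with $q=5$. Since $f \geq 945$, the number $105$ is less than $9/4$ units. By (\ref{eq:units}), we have $B \geq 15$ and
\[ |\cA\res{e}| - 1 \geq \max\left\{ \frac{225}{4B} + \frac14,\ \frac{225}{2B} - \frac34 \right\}. \]
Multiply by $B/6-1$. The first term gives an increasing function of $B$ whose value at $B=36$ is $145/16$. The second gives a concave function whose values at $B=15$ and $B=36$ are $81/8$ and $95/8$. So the left side of (\ref{eq:reduce}) exceeds $9$ for every $B \geq 15$, a contradiction.

\medskip
Thus $W$ is empty, $H$ is a perfect matching, and the key lemma follows from Lemma~\ref{lem:relevant}. This completes the proof of Theorem~\ref{thm:cross} and of the main result.
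\end{proof}

\section{Concluding Remarks}

Our results also apply to \emph{near-perfect matchings}, the matchings of $K_{2n-1}$ with $n-1$ edges. For these, the following bound was proved in \cite{Lindzey18} for fixed $t$ and large $n$, and the case of equality was left open.

\begin{corollary}
If $n \geq 3t/2+1$, then a $t$-intersecting family of near-perfect matchings of $K_{2n-1}$ has at most $(2(n-t)-1)!!$ members. Equality holds if and only if the family consists of all near-perfect matchings that contain $t$ fixed disjoint edges.
\end{corollary}
\begin{proof}
In each member, join the unmatched vertex to a new vertex $v$, and apply Corollary~\ref{cor:gm}. In the case of equality, the new family is canonical, with some core $C$. As $n-t \geq 2$, two of its members share only the edges of $C$. They share $t$ edges that avoid $v$, so $C$ does not cover $v$.
\end{proof}

Theorem~\ref{thm:cross} cannot be replaced by the bound $|\cA||\cB| \leq f^2$. For $n=7$ and $t=4$ we have $f=15$, while a single matching is $4$-intersected by $323>15^2$ matchings.

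Our argument does not settle the conjecture of Ellis, Friedgut, and Pilpel for the values of $n$ left open in \cite{KKLS}. In $K_{n,n}$, two edges can be switched in only one way. The gain of $3/2$ in the proof of Lemma~\ref{lem:bad} then drops to $1/2$, and the exchange lemma says nothing. We have also not proved a stability version of Theorem~\ref{thm:main}. It would be interesting to determine, for all $n$ and $t$, the largest $t$-intersecting families of perfect matchings that lie in no Frankl family.

\begin{thebibliography}{99}

\bibitem{AK97}
R.~Ahlswede and L.~H. Khachatrian.
\newblock The complete intersection theorem for systems of finite sets.
\newblock {\em European J. Combin.}, 18:125--136, 1997.

\bibitem{AK99}
R.~Ahlswede and L.~H. Khachatrian.
\newblock A pushing-pulling method: new proofs of intersection theorems.
\newblock {\em Combinatorica}, 19:1--15, 1999.

\bibitem{CameronKu}
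P.~J. Cameron and C.~Y. Ku.
\newblock Intersecting families of permutations.
\newblock {\em European J. Combin.}, 24:881--890, 2003.

\bibitem{CDFL}
G.~Chase, N.~Dafni, Y.~Filmus, and N.~Lindzey.
\newblock Uniqueness for 2-intersecting families of permutations and perfect matchings.
\newblock arXiv:2210.00245, 2022.

\bibitem{EllisFP11}
D.~Ellis, E.~Friedgut, and H.~Pilpel.
\newblock Intersecting families of permutations.
\newblock {\em J. Amer. Math. Soc.}, 24:649--682, 2011.

\bibitem{FMS21}
S.~Fallat, K.~Meagher, and M.~N. Shirazi.
\newblock The {E}rd\H{o}s--{K}o--{R}ado theorem for 2-intersecting families of perfect matchings.
\newblock {\em Algebraic Combinatorics}, 4(4):575--598, 2021.

\bibitem{Filmus17}
Y.~Filmus.
\newblock The weighted complete intersection theorem.
\newblock {\em J. Combin. Theory Ser. A}, 151:84--101, 2017.

\bibitem{Frankl87}
P.~Frankl.
\newblock The shifting technique in extremal set theory.
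\newblock In {\em Surveys in Combinatorics 1987}, pages 81--110. Cambridge University Press, 1987.

\bibitem{GodsilMeagher}
C.~Godsil and K.~Meagher.
\newblock {\em Erd\H{o}s--Ko--Rado Theorems: Algebraic Approaches}.
\newblock Cambridge University Press, 2015.

\bibitem{GodsilM15}
C.~Godsil and K.~Meagher.
\newblock An algebraic proof of the {E}rd\H{o}s--{K}o--{R}ado theorem for intersecting families of perfect matchings.
\newblock {\em Ars Math. Contemp.}, 12(2):205--217, 2016.

\bibitem{KKLS}
N.~Keller, A.~Kupavskii, N.~Lifshitz, and O.~Sheinfeld.
\newblock A complete intersection theorem for large permutation groups.
\newblock arXiv:2607.00318, 2026.

\bibitem{Kupavskii23}
A.~Kupavskii.
\newblock Erd\H{o}s--{K}o--{R}ado type results for partitions via spread approximations.
\newblock arXiv:2309.00097, 2023.

\bibitem{Lindzey17}
N.~Lindzey.
\newblock Erd\H{o}s--{K}o--{R}ado for perfect matchings.
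\newblock {\em European J. Combin.}, 65:130--142, 2017.

\bibitem{Lindzey18}
N.~Lindzey.
\newblock Intersecting families of perfect matchings.
\newblock arXiv:1811.06160, 2018.

\bibitem{Meagher09}
K.~Meagher.
\newblock The {E}rd\H{o}s--{K}o--{R}ado theorem for perfect matchings.
\newblock arXiv:0911.3669, 2009.

\bibitem{MeagherM05}
K.~Meagher and L.~Moura.
\newblock Erd\H{o}s--{K}o--{R}ado theorems for uniform set-partition systems.
\newblock {\em Electron. J. Combin.}, 12(1):R40, 2005.

\bibitem{PachTardos}
J.~Pach and G.~Tardos.
\newblock Cross-intersecting families of vectors.
\newblock arXiv:1405.2805, 2014.

\end{thebibliography}

\end{document}
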